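# The learning curve of online SGD for networks of extensive width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the high-dimensional limit of one-pass SGD for a two-layer teacher–student network whose widths are proportional to the input dimension $d$. The activation is a general smooth function, the step size need not vanish in the Saad–Solla normalization, and the number of samples is proportional to the number of parameters. The test error and the spectrum of the weights converge to deterministic limits, given by the unique solution of an explicit Hamilton–Jacobi equation. Throughout this regime, all overlaps between a student neuron and any other neuron are at most $d^{-1/2+o(1)}$. No closure, Gaussian-equivalence or boundedness assumption is made on the trajectory.

## 1. The problem and previous results

Saad and Solla [1] derived exact learning curves for online SGD in committee machines of fixed width, and Goldt et al. [2] proved them. Their equations track every overlap between two neurons. When both widths grow like $d$, there are of order $d^2$ overlaps, and learning beyond the linear part of the target takes of order $d^2$ steps. Finding the exact dynamics in this *extensive-width* regime has been an open problem; see [7, 8, 10].

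The best previous results are as follows.

- **Teachers of bounded width.** Rigorous results allow a growing student [3], including proportional width for $O(d)$ steps [4].
- **Special activations.** Scaling laws for SGD with growing teachers are known for quadratic activations and for activations without low-degree Hermite components [5]. For quadratic networks of extensive width, the population gradient flow is analysed in [6]. The empirical gradient flow is analysed by non-rigorous mean-field theory in [7].
- **General activations, statics.** The replica analysis of [8] predicts that Hermite components of degree at least three act as noise until neurons specialize.
- **General activations, dynamics.** Zhou, Barbier and Goldt [10] study extensive-width committee machines with a vanishing step size. They assume that the order parameters concentrate, and close their equations by a Gaussian approximation.

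We prove an exact limit for general smooth activations, for both fixed and slowly vanishing step sizes. To my knowledge neither case was known. We also show that the Gaussian closure of [10] is not exact in our model.

The method comes from García Malaxechebarría, Paquette, Fazel and Drusvyatskiy [9], who treat diagonal linear networks, building on [11]. They keep the step size fixed, find a resolvent statistic whose second-order expansion closes into a PDE, and conclude by stability of that PDE. Their closure uses commuting matrices. Here the student and teacher matrices do not commute, and we obtain closure by making the spectral parameter a *function of the teacher matrix*. We prove the required a priori bounds by concentration over the initialization, conditionally on the data.

Our result concerns smooth activations and fixed readouts. We normalize each neuron, whereas [10] normalizes the whole weight matrix. We do not treat the longer time scale of specialization.

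## 2. Main result

Let $W\in\mathbb R^{m\times d}$ and $W_*\in\mathbb R^{m_*\times d}$ have unit rows $w_i$ and $w_j^*$. Set
$$f_W(x)=\frac1{\sqrt m}\sum_{i\le m}\sigma(\langle w_i,x\rangle),\qquad f_*(x)=\frac1{\sqrt m}\sum_{j\le m_*}v_j\,\sigma_*(\langle w_j^*,x\rangle).$$
A sample consists of $x\sim N(0,I_d)$ and the label $f_*(x)+\zeta$, with independent noise $\zeta\sim N(0,\rho_0)$, $\rho_0\ge0$. The residual is $r=f_W(x)-f_*(x)-\zeta$, and the risk is $\mathcal R(W)=\mathbb E r^2$.

The rows of $W_0$ are independent and uniform on the sphere. Each step of spherical SGD uses a fresh sample:
$$w_i^+=\frac{w_i+\xi_i}{\|w_i+\xi_i\|},\qquad \xi_i=-\frac{\eta}{\sqrt m}\,r\,\sigma'(\langle w_i,x\rangle)P_ix,\qquad P_i=I-w_iw_i^\top .$$
One step corresponds to time $h=\eta/m$.

Let $\mu_k,\mu_k^*$ be the coefficients of $\sigma,\sigma_*$ in the orthonormal Hermite basis. Put
$$a=2\mu_2^2,\qquad c=\sum_{k\ge3}k\mu_k^2,\qquad \rho_\sigma=\sum_{k\ge3}\mu_k^2,$$
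$$A=2\mu_2\mu_2^*\sum_jv_jw_j^*w_j^{*\top},\qquad b_*=\mathbb E[xf_*(x)],\qquad S=W^\top W,\qquad \tau=\tfrac1d\operatorname{tr}.$$

**Assumptions.**

1. The functions $\sigma,\sigma_*$ are $C^2$ with bounded first and second derivatives, $\mu_0=\mu_0^*=0$, and $\mu_1\ne0$. Examples are tanh, erf, and centred softplus, GELU and SiLU.
2. We have $m/d\to\kappa\in(0,\infty)$. The teacher is deterministic, with $m_*/d$, $\|W_*\|$ and $\max_j|v_j|$ bounded. The spectral distribution of $A$ converges to a law $\nu$, and $\rho_0+\mathbb Ef_*^2-\|b_*\|^2\to\rho$.
3. The step size is $\eta=\gamma_d/d$, where $\gamma_d=d^{-o(1)}$ and $\gamma_d\to\gamma\in[0,\,2/\mathbb E\sigma'^2)$. Here $\mathbb E\sigma'^2=\mu_1^2+a+c$.

The upper bound on $\gamma$ is the usual stability condition $\eta\|\nabla_Wf_W\|_F^2<2$.

**The limit equation.** Fix a compact interval $\mathcal I$ containing the spectra of all the matrices $A$, and write $\alpha$ for its coordinate. Let $\mathcal C$ be the cone of nonnegative continuous functions on $\mathcal I$, with the sup norm. For a function $\Psi(t,y)$ on $[0,\infty)\times\mathcal C$, primes denote derivatives in $y$. Define
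$$g_j=\Psi'(t,y)[y^j]\quad(j=0,1,2),\qquad g_A=\Psi'(t,y)[\alpha y],$$
$$s_A(t)=\Psi'(t,0)[\alpha],\qquad s_2(t)=-\Psi''(t,0)[1,1].$$
With $\nu(y)=\int y\,d\nu$, the equation is
$$\partial_t\Psi=2\,(g_A+ag_0-a\kappa-\lambda g_1)+\gamma R\,\Big[(\nu(y)-g_2)(ag_0+c\kappa-cg_1)-ag_1^2\Big],\tag{1}$$
where
$$R=\frac{\rho+\rho_\sigma+(as_2-2s_A)/(2\kappa)}{1-\gamma\mu_1^2/2},\qquad \lambda=\frac{s_A-as_2}{\kappa}+\frac{\gamma R(a+c)}2.\tag{2}$$
The initial condition is
$$\Psi_0(y)=\min_{\omega>0}\big\{\nu(\log(1+\omega y))+\omega-\kappa-\kappa\log(\omega/\kappa)\big\}.\tag{3}$$

Call $\Psi$ an *admissible solution* if it satisfies (1)–(3) in time-integrated form and the following hold.

- The derivatives $\Psi',\Psi'',\Psi'''$ are bounded and Lipschitz on $\mathcal C$, locally uniformly in $t$.
- We have $R\ge0$, $g_0\ge0$, $0\le g_1\le\kappa$ and $0\le g_2\le\nu(y)$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(d^{-C})$ for every $C$. Write
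$$Q=WW^\top,\qquad M=WW_*^\top,\qquad \theta(W)=\max\Big\{\max_{i\ne j}|Q_{ij}|,\ \max_{i,j}|M_{ij}|\Big\}.$$

**Theorem.** There is a unique admissible solution, and it exists for all $t\ge0$. For every $0<t_0<T<\infty$, the following hold as $d\to\infty$.

1. Almost surely, $\mathcal R(W_{\lfloor t/h\rfloor})\to R(t)$ uniformly on $[t_0,T]$.
2. Almost surely, for every $y\in\mathcal C$ and uniformly on $[0,T]$,
$$\Psi_d(t,y):=\tfrac1d\log\det\big(I+y(A)S_{\lfloor t/h\rfloor}\big)\longrightarrow\Psi(t,y).$$
In particular, constant functions $y$ determine the limiting spectral law of $S$.
3. For every $\varepsilon>0$, w.o.p. $\max_{k\le T/h}\theta(W_k)\le d^{-1/2+\varepsilon}$.

For $\gamma>0$, time $t$ corresponds to about $t\,md/\gamma$ samples. The restriction $t\ge t_0$ excludes an initial layer in which the linear part of the target is fitted.

## 3. One-step estimates

In finite-dimensional formulas, $\kappa,\gamma,\rho,\nu$ denote their values before the limit. Matrix norms are operator norms unless marked $F$.

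We use Pisier's inequality [12]. If $G,G'$ are independent standard Gaussian vectors and $F$ is locally Lipschitz, of polynomial growth, with values in a finite-dimensional normed space, then
$$\|F(G)-\mathbb EF(G)\|_{L^q}\le\tfrac\pi2\|F'(G)[G']\|_{L^q}.\tag{P}$$
For real-valued $F$, the right side is at most $C_q\|\nabla F\|_{L^q}$.

Fix $T$, put $n=\lceil T/h\rceil$, and fix a sufficiently small $\varepsilon>0$. Write $X=\tilde O(B)$ if $\|X\|_{L^q}\le C_qd^{C\varepsilon}B$ for all $q$, with $C$ independent of $q$ and $\varepsilon$. This notation is stable under products and under maxima over polynomially many indices. It implies the corresponding w.o.p. bound with a larger $C$.

Define
$$b=m^{-1/2}\sum_iw_i,\qquad \delta=\mu_1b-b_*,\qquad p_i=\sqrt m\,\langle\delta,w_i\rangle,$$
$$s_j=\tau(S^j),\qquad s_A=\tau(AS),\qquad \eta_1=\eta/\sqrt m.$$
Then $\delta=\mathbb E[rx]$, $s_1=\kappa$ and $\eta_1^2d=\gamma h$.

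For a constant $K$ to be chosen in Section 6, let
$$\mathcal N(W)=\max\Big\{d^{-\varepsilon}\|W\|,\ \ d^{1/5}\theta(W),\ \ K^{-1}\max_i(Q^2)_{ii},\ \ K^{-1}\|\delta\|\Big\}.$$
Call $W$ *regular* if $\mathcal N(W)\le2$. A regular state has $\|b\|=O(1)$, because $\mu_1\neq0$. Within Frobenius distance one of a regular state, $\mathcal N$ is $O(d^{1/5})$-Lipschitz.

Constants may depend on $K$ unless stated otherwise. One-step estimates are conditional on the current state and uniform over regular states. The symbol $\Delta$ denotes a one-step increment.

Let $\phi(t)=\sum_{k\ge2}\mu_k^2t^k$ and $\phi_*(t)=\sum_{k\ge2}\mu_k\mu_k^*t^k$. Both are $C^2$ on $[-1,1]$. For unit $w$, Hermite orthogonality gives
$$\mathbb E[r\,\sigma(\langle w,x\rangle)]=\mu_1\langle\delta,w\rangle+\frac{U(w)}{\sqrt m},\qquad U(w)=\sum_j\phi(\langle w,w_j\rangle)-\sum_jv_j\phi_*(\langle w,w_j^*\rangle).\tag{4}$$
Let $\mathcal D$ have rows $\mathcal D_i=\nabla U(w_i)$. With functions applied entrywise, put
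$$z=Wx,\qquad u=\sigma'(z)-\mu_1\mathbf 1,\qquad u_*=\sigma_*'(W_*x)-\mu_1^*\mathbf 1,\qquad \bar\sigma=\tfrac1m\sum_i\sigma'(z_i).$$

**Lemma 1.** Let $W$ be regular, and let $e$ denote any fixed unit vector.

(i) The variables $r$, $z_i$, $\langle e,u\rangle$ and $\langle e,u_*\rangle$ are $\tilde O(1)$. The variables $\bar\sigma-\mu_1$, $\|u\|^2/m-(a+c)$ and $\|x\|^2/d-1$ are $\tilde O(d^{-1/2})$.

(ii) $\mathbb Er^2+\mathbb E[r^2\langle e,x\rangle^2]\le C$.

(iii) We have $\|\mathcal D\|=\tilde O(1)$ and $\mathcal D_i=(aS-A+cI)w_i+\tilde O(d^{-1/5})$. Also,
$$\mathbb Eux^\top=\sqrt2\mu_2W,\qquad \|\mathbb Euu^\top-aQ-cI\|_F=O(d^{3/10}),$$
$$\mathcal R_\perp:=\mathcal R-\|\delta\|^2=\rho+\rho_\sigma+\frac{as_2-2s_A}{2\kappa}+O(d^{-1/5}).\tag{5}$$

(iv) There are scalars $\varrho_i=\tilde O(d^{-3/2})$ and $\varsigma_i=h\mu_1p_i+\tilde O(d^{-2})$ such that
$$\begin{aligned}
\Delta w_i&=-\eta_1r\sigma'(z_i)x+\varrho_iw_i+\tilde O(d^{-3}),\\
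\mathbb E\Delta w_i&=-\eta_1\mu_1\delta-h\mathcal D_i+\varsigma_iw_i+\tilde O(d^{-3}),\\
\Delta b&=-\eta\bar\sigma rx+\tilde O(d^{-3/2}),\\
\mathbb E\Delta b&=-\eta\mu_1\delta+\tilde O(d^{-2}).
\end{aligned}$$

*Proof.* (i) Apply (P), using $\|W\|\le2d^\varepsilon$ and the bounds on the derivatives of the activations.

(ii) Gaussian integration by parts gives $\mathbb E[r^2\langle e,x\rangle^2]\le2\mathbb Er^2+4\mathbb E(\partial_er)^2$. The function $f_*$ is $O(1)$-Lipschitz. Since $|\phi'(t)|\le C|t|$,
$$\mathbb E\|\nabla_xf_W\|^2=\mu_1^2\|b\|^2+\frac1m\sum_{i,j}Q_{ij}\phi'(Q_{ij})\le C.$$
As $r$ is centred, (P) also bounds $\mathbb Er^2$.

(iii) We have $\mathbb Euu^\top=\phi'(Q)$ and $\mathbb Euu_*^\top=\phi_*'(M)$. By (i), both have norm $\tilde O(1)$. Hence so does
$$\mathcal D=\phi'(Q)W-\phi_*'(M)\operatorname{diag}(v)W_*.$$
The formula for $\mathbb Eux^\top$ is integration by parts. For the two approximations, use $\phi'(1)=a+c$, $\phi'(t)=at+O(t^2)$, $\phi_*'(t)=2\mu_2\mu_2^*t+O(t^2)$, and
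$$\sum_{j\ne i}Q_{ij}^4+\sum_jM_{ij}^4\le C\theta^2.$$
Finally,
$$\mathcal R_\perp=\rho+\frac1m\sum_{i,j}\phi(Q_{ij})-\frac2m\sum_{i,j} v_j\phi_*(M_{ij}).$$
The terms of degree at least three contribute $\rho_\sigma$ from the diagonal of $Q$ and $O(\theta)$ from all other entries.

(iv) Since $\xi_i\perp w_i$,
$$\Delta w_i=\xi_i-\tfrac12\|\xi_i\|^2w_i+O(\|\xi_i\|^3),\qquad \|\xi_i\|=\tilde O(d^{-1}).$$
By (4), $\mathbb E\xi_i=-P_i(\eta_1\mu_1\delta+h\mathcal D_i)$. This gives the first two formulas. Sum them over $i$, using the bounds on $\|W\|$ and $\|\mathcal D\|$ and the bound $\|p\|_2=\sqrt m\|W\delta\|=\tilde O(\sqrt d)$. ∎

Put $L=(\log d)^{3/4}$.

**Lemma 2.** W.o.p., $\max_i|p_i(W_k)|\le L$ for every $k\le n$ such that $W_0,\dots,W_{k-1}$ are regular.

*Proof.* Expand
$$\Delta p_i=\sqrt m\,\big(\langle\Delta\delta,w_i\rangle+\langle\delta,\Delta w_i\rangle+\langle\Delta\delta,\Delta w_i\rangle\big).$$
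Since $\|\Delta w_j\|\le\|\xi_j\|$, the last term is at most $C\eta^2r^2\|x\|^2$ in absolute value. Lemma 1 and $hp_i^2\le\eta\|\delta\|^2$ give
$$\mathbb E\Delta p_i=-\eta\mu_1^2p_i+O(\eta),\qquad \Delta p_i=-\sqrt m\,\eta\mu_1\bar\sigma rz_i+\tilde O(d^{-1}).$$
Thus $\Delta p_i=\tilde O(d^{-1/2})$, and its conditional variance is $O(\eta)$ by Lemma 1(ii).

Solve this linear recursion. It expresses $p_i(W_k)$ as $(1-\eta\mu_1^2)^kp_i(W_0)+O(1)$ plus a weighted sum of martingale differences, which we set to zero at irregular states. Their total conditional variance is $O(1)$.

Truncating the differences at $d^{-1/4}$ and recentring changes the sum by $o(1)$ w.o.p. Freedman's inequality [13] gives the tail bound $2\exp(-x^2/(2V+2Bx/3))$ for total conditional variance at most $V$ and increments at most $B$. So the sum exceeds $L/2$ in absolute value with probability $\exp(-\Omega(L^2))$. The initial value has bounded sub-Gaussian norm. A union bound over $i$ and $k$ finishes the proof. ∎

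## 4. Concentration over the initialization

Given the data, the student neurons are exchangeable. We show that training amplifies perturbations of the initialization by at most $d^{o(1)}$. Concentration then forces all neurons to have nearly the same statistics.

Realize $W_0$ by normalizing the rows $G_i$ of a standard Gaussian matrix $G$. Let $\mathbf g$ be the gradient of $W\mapsto f_W(x)$ on the product of spheres, viewed as a vector. Its blocks are $m^{-1/2}\sigma'(z_i)P_ix$. Choose a constant $\vartheta>0$ with $\lim\gamma_d\,\mathbb E\sigma'^2<2-2\vartheta$.

Let $\mathcal M_k$ be the maximum of the numbers $\sqrt d/(2\|G_i\|)$ and, over all steps $l<k$ and all $i$, of
$$\frac{|p_i(W_l)|}{L},\qquad \frac{|r_l|}{d^{1/10}},\qquad \frac{\|x_l\|^2}{2d},\qquad \frac{\eta\|\mathbf g_l\|^2-2+3\vartheta}{\vartheta}.$$
Put $\mathcal N_k=\max_{l\le k}\mathcal N(W_l)$. Lemmas 1 and 2 show that
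$$\text{w.o.p., }\quad \mathcal N_k\le2\ \text{ implies }\ \mathcal M_k\le1.\tag{6}$$

Take a smooth $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $\chi_k=\psi(\mathcal N_k)\psi(\mathcal M_k)$. Let $J_l=\partial W_l/\partial W_0$, a linear map between tangent spaces carrying the Frobenius norm.

**Lemma 3.** The variable $J^*=\mathbf 1_{\{\chi_k>0\}}\max_{l\le k}\|J_l\|$ satisfies $\|J^*\|_{L^q}\le d^{o(1)}$ for every $q$, uniformly in $k\le n$.

*Proof.* Let $\mathcal E_l$ be the event that $W_0,\dots,W_{l-1}$ are regular and $\mathcal M_l\le2$. These events decrease in $l$, and $\{\chi_k>0\}\subset\mathcal E_k$.

Consider step $l$, and let $\mathsf T$ be the derivative of the update map. The tangential part of the derivative of $W\mapsto W+\xi$ is $I-\eta\mathbf{gg}^\top-H$, where $H$ is block diagonal with blocks
$$H_i=\eta_1r\big[\sigma''(z_i)P_ixx^\top P_i-z_i\sigma'(z_i)P_i\big].$$
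Differentiating $\langle\xi_i,w_i\rangle=0$ shows that the normal part sends a tangent vector $V$ to the rows $-\langle\xi_i,V_i\rangle w_i$. Normalization is a contraction outside the unit ball. Hence, with $\Xi=\bigoplus_i\xi_i\xi_i^\top$,
$$\mathsf T^\top\mathsf T\preceq(I-\eta\mathbf{gg}^\top-H)^2+\Xi.$$

On $\mathcal E_{l+1}$ we have $\eta\|\mathbf g\|^2\le2-\vartheta$. Therefore
$$(I-\eta\mathbf{gg}^\top)^2\preceq I-\vartheta\eta\,\mathbf{gg}^\top,\qquad \eta(\mathbf{gg}^\top H+H\mathbf{gg}^\top)\preceq\vartheta\eta\,\mathbf{gg}^\top+2\vartheta^{-1}H^2.$$
It follows that $\mathsf T^\top\mathsf T\preceq I+B$, where $B=-2H+CH^2+\Xi$. On the same event $\|H\|+\|\Xi\|=o(1)$. So for each integer $q\ge1$,
$$(I+B)^q\preceq I-2qH+C_q(H^2+\Xi).$$

Put $X=J_lJ_l^\top$. The Lieb–Thirring inequality [14] states that $\operatorname{tr}(X^{1/2}YX^{1/2})^q\le\operatorname{tr}(X^qY^q)$ for $X,Y\succeq0$. On $\mathcal E_{l+1}$ it gives
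$$\operatorname{tr}(J_{l+1}J_{l+1}^\top)^q\le\operatorname{tr}\Big(X^q\big[I-2qH+C_q(H^2+\Xi)\big]\Big).\tag{7}$$

We now average over the fresh sample. We may assume that $W_l$ is regular and that $\max_i|p_i|\le2L$, since otherwise $\mathcal E_{l+1}$ fails. Lemma 1(i)–(ii) gives $\mathbb E(H^2+\Xi)\preceq C\eta_1^2d\,I\preceq ChI$. Taking the spherical Hessian of (4) gives
$$\mathbb EH_i=h\big[P_i\nabla^2U(w_i)P_i-(\mu_1p_i+\langle w_i,\mathcal D_i\rangle)P_i\big].$$
Here $|\langle w_i,\mathcal D_i\rangle|\le C(1+(Q^2)_{ii})\le C$, and the teacher part of $\nabla^2U$ is bounded. In the student part, $P_i$ removes the term $j=i$. The other terms satisfy $\phi''(Q_{ij})\ge-C\theta$, because $\phi''(0)\ge0$. Their sum is therefore at least $-C\theta\|W\|^2I=-o(1)I$. Thus $\mathbb EH\succeq-CLhI$.

The conditions imposed on the fresh sample by $\mathcal E_{l+1}$ hold w.o.p. Inserting their indicator changes $\mathbb EH$ by $O(d^{-10})$. Iterating (7) now yields
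$$\mathbb E\big[\mathbf 1_{\mathcal E_l}\operatorname{tr}(J_lJ_l^\top)^q\big]\le md\,(1+C_qLh)^n\le d^{2+o(1)}.$$
Summing over $l\le k$ gives $\|J^*\|_{L^{2q}}\le d^{2/q+o(1)}$. Since $q$ is arbitrary and $L^q$ norms increase with $q$, the lemma follows. ∎

Let $\mathcal T$ be the first $k$ with $\mathcal N(W_k)>1$.

**Proposition 4.** W.o.p., every $k<\mathcal T$ with $k\le n$ satisfies
$$\|W_k\|\le\tfrac12d^\varepsilon,\qquad \theta(W_k)\le d^{-1/4},$$
$$\max_i\big|w_i^\top Sw_i-s_2/\kappa\big|+\max_i\big|w_i^\top Aw_i-s_A/\kappa\big|\le d^{-1/4}.\tag{8}$$
If $\mathcal T>n$ w.o.p., then $d^{-1/4}$ can be replaced by $d^{-1/2+C\varepsilon}$.

*Proof.* For fixed data, $\chi_k$ and $\chi_kW_k$ are Lipschitz functions of $G$. Where $\chi_k>0$, we have $\|\partial W_0/\partial G\|\le4/\sqrt d$, and the quantities defining $\mathcal M_k$ have polynomially bounded derivatives in $G$ or $W_l$. Hence, almost everywhere,
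$$\|\nabla_G\chi_k\|\le Cd^{-1/2}J^*\big(d^{1/5}\mathbf 1_{\{\mathcal N_k>1\}}+d^C\mathbf 1_{\{\mathcal M_k>1\}}\big).\tag{9}$$
By (6) and Lemma 3, this is $\tilde O(d^{-3/10})$.

Let $F$ be one of $Q_{ij}$ with $i\neq j$, $M_{ij}$, $w_i^\top Sw_i$ or $w_i^\top Aw_i$. At regular states, $F$ and its gradient are $\tilde O(1)$. Apply (P) conditionally on all the samples, and then integrate over the samples:
$$\chi_kF(W_k)-\mathbb E[\chi_kF(W_k)\mid\text{data}]=\tilde O(d^{-3/10}).$$

The algorithm commutes with permutations of the student neurons, and $\chi_k$ is invariant under them. The conditional mean therefore does not depend on the student indices. By (6), w.o.p. $\chi_k=1$ for $k<\mathcal T$. Each observable is then within $d^{-3/10+C\varepsilon}$ of its average over the student indices. The four averages are
$$\frac{\|b\|^2-1}{m-1},\qquad \frac{\langle b,w_j^*\rangle}{\sqrt m},\qquad \frac{s_2}\kappa,\qquad \frac{s_A}\kappa.$$
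This proves (8) and the bound on $\theta$.

Next apply (P) to $\chi_kW_k$ in operator norm. Its derivative in direction $G'$ is
$$\chi_kJ_k\,\frac{\partial W_0}{\partial G}[G']+W_k\langle\nabla_G\chi_k,G'\rangle.$$
The second term is $\tilde O(d^{-3/10})$. Given $G$ and the data, the first is a centred Gaussian matrix whose bilinear forms on unit vectors have variance at most $16(J^*)^2/d$. A union bound over $1/4$-nets of the two spheres bounds its norm in $L^q$ by $C_qJ^*$.

The conditional mean of $\chi_kW_k$ has identical rows, so its norm is $\|\mathbb E[\chi_kb_k\mid\text{data}]\|\le C$. Thus $\|\chi_kW_k\|$ is $d^{o(1)}$ in every $L^q$. This proves the operator norm bound.

Finally, if $\mathcal T>n$ w.o.p., the right side of (9) vanishes w.o.p. The same argument then gives $\tilde O(d^{-1/2})$ in place of $\tilde O(d^{-3/10})$. ∎

## 5. A second-order expansion for spectral statistics

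Let $\mathcal F(S)$ be one of $s_2,s_3,s_4,s_A$, or $\frac1d\log\det(I+YS)$ with $Y=y(A)$ and $y\in\mathcal C$ fixed. Its second derivative is a finite sum
$$\mathcal F''(S)[Z,Z]=\sum\tau(B_1ZB_2Z)$$
with symmetric matrices $B_1,B_2$ depending on $S$.

At a state $W$, define $\lambda$ by the second formula in (2), with $\mathcal R(W)$ in place of $R$. Put
$$\mathcal B=AS+SA-2aS^2-2\lambda S+\gamma\mathcal R\kappa(a+c)I,\qquad \Sigma=aS^2+cS,$$
$$\mathcal Q(B_1,B_2)=\tau(B_1)\tau(B_2\Sigma)+\tau(B_2)\tau(B_1\Sigma)+2a\,\tau(B_1S)\tau(B_2S),$$
$$\mathcal L\mathcal F=\mathcal F'(S)[\mathcal B]+\frac{\gamma\mathcal R}2\sum\mathcal Q(B_1,B_2).$$

**Proposition 5.** W.o.p., for all $k<\mathcal T$ with $k\le n$,
$$\Big|\mathcal F(S_k)-\mathcal F(S_0)-h\sum_{l<k}\mathcal L\mathcal F(W_l)\Big|\le d^{-1/6}.$$

*Proof.* By Lemma 2 and Proposition 4, it suffices to analyse steps from regular states satisfying (8) and $\max_i|p_i|\le L$.

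*Removing the fast drift.* The term $-\eta_1\mu_1\delta$ in Lemma 1(iv) can be much larger than $h$, but it is common to all neurons. Define
$$\tilde w_i=w_i-b/\sqrt m,\qquad \hat w_i=\pi(\tilde w_i).$$
Here $\pi(w)$ is $w/\|w\|$ multiplied by a fixed smooth radial cutoff, equal to one on $1/2\le\|w\|\le2$ and vanishing near zero and infinity. Its derivatives are bounded independently of $d$. We have $\|\hat W-W\|_F=O(1)$. Lemma 1 gives
$$\Delta\tilde w_i=-\eta_1ru_ix+\tilde O(d^{-3/2}),\qquad \mathbb E\Delta\tilde w_i=-h\mathcal D_i+\varsigma_iw_i+\tilde O(d^{-5/2}),$$
with $\varsigma_i=\tilde O(d^{-2})$.

The derivatives of $\pi$ at $\tilde w_i$ and at $w_i$ differ by $O(d^{-1/2})$. Also $\pi'(w_i)=P_i$ and $\langle w_i,\Delta\tilde w_i\rangle=\tilde O(d^{-3/2})$. Taylor's formula therefore gives
$$\mathbb E\Delta\hat w_i=-hP_i\mathcal D_i-\tfrac12\gamma h\,\mathbb E[r^2u_i^2]\,w_i+\tilde O(d^{-5/2}).$$

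The derivative of $r$ with respect to $x$ in direction $w_i$ is
$$m^{-1/2}\Big(p_i+\sum_jQ_{ij}u_j-\sum_jv_jM_{ij}u_{*j}\Big)=\tilde O(d^{-1/2}).$$
By (P) in that one coordinate, $r$ is within $\tilde O(d^{-1/2})$ of a variable independent of $z_i$. Hence $\mathbb E[r^2u_i^2]=\mathcal R\,(a+c)+\tilde O(d^{-1/2})$. Together with Lemma 1(iii) and (8), this yields
$$\big\|\mathbb E\Delta\hat W-hW(A-aS-\lambda I)\big\|_F=h\,\tilde O(d^{3/10}),\tag{10}$$
$$\|\Delta\hat W-X\|_F=\tilde O(d^{-1}),\qquad X:=-\eta_1r\,ux^\top,\qquad\|X\|_F=\tilde O(d^{-1/2}).\tag{11}$$

*Expanding the statistic.* Let $F(W)=\mathcal F(W^\top W)$. Its derivatives are normalized traces of products of the directions with matrices of norm $\tilde O(1)$. With respect to the Frobenius norm, $F'$ is therefore $\tilde O(d^{-1/2})$, while $F''$ and $F'''$ are $\tilde O(d^{-1})$. By (11),
$$\Delta F(\hat W)=F'(\hat W)[\Delta\hat W]+\tfrac12F''(\hat W)[X,X]+\tilde O(d^{-5/2}).$$
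Replacing $\hat W$ by $W$ in a normalized trace whose factors all have norm $\tilde O(1)$ costs $\tilde O(d^{-1/2})$. By (10), the first term therefore has mean
$$h\,\mathcal F'(S)[AS+SA-2aS^2-2\lambda S]+h\,\tilde O(d^{-1/5}).$$

Put $\tilde u=\hat W^\top u$, $\hat S=\hat W^\top\hat W$ and $Z=\tilde ux^\top+x\tilde u^\top$. The second term equals
$$\eta_1^2r^2\Big(\|u\|^2\mathcal F'(\hat S)[xx^\top]+\tfrac12\mathcal F''(\hat S)[Z,Z]\Big),$$
and
$$\operatorname{tr}(B_1ZB_2Z)=(x^\top B_1x)(\tilde u^\top B_2\tilde u)+(x^\top B_2x)(\tilde u^\top B_1\tilde u)+2(x^\top B_1\tilde u)(x^\top B_2\tilde u).$$
Each bilinear form has gradient $\tilde O(\sqrt d)$ in $x$. By (P) and Lemma 1(iii), for a fixed symmetric $B$ of norm $\tilde O(1)$,
$$\frac1d\big(x^\top Bx,\ \ x^\top B\tilde u,\ \ \tilde u^\top B\tilde u\big)=\big(\tau(B),\ \ \sqrt2\mu_2\tau(BS),\ \ \tau(B\Sigma)\big)+\tilde O(d^{-1/5}).$$
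These estimates hold in every $L^q$, so we may multiply by $r^2$ before averaging. We obtain
$$\mathbb E\Delta F(\hat W)=h\,\mathcal L\mathcal F+h\,\tilde O(d^{-1/5}).$$

*The martingale.* Since $X$ has rank one, $F'(\hat W)[X]=\tilde O(d^{-3/2})$. By (11), $\Delta F(\hat W)=\tilde O(d^{-3/2})$. Burkholder's inequality bounds the martingale over $n=\tilde O(d^2)$ steps by $\tilde O(d^{-1/2})$. Finally, $F(\hat W)-F(W)=\tilde O(d^{-1/2})$ at both endpoints. ∎

## 6. Removing the stopping time

Put $\beta=\gamma\mu_1^2<2$. By Lemma 1,
$$\Delta\|\delta\|^2=\eta\mu_1^2\big(-2r\langle\delta,x\rangle+\beta r^2\big)+\tilde O(d^{-3/2}).$$
The bracket has mean $-(2-\beta)\|\delta\|^2+\beta\mathcal R_\perp$. Set $\iota=\eta\mu_1^2(2-\beta)$ and solve the recursion. The weighted martingale and the accumulated errors are both $\tilde O(d^{-1/2})$. So w.o.p., uniformly for $k<\mathcal T$ with $k\le n$,
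$$\|\delta_k\|^2=(1-\iota)^k\|\delta_0\|^2+\frac{\beta}{2-\beta}\sum_{l<k}\iota(1-\iota)^{k-1-l}\mathcal R_\perp(W_l)+o(1).\tag{12}$$

W.o.p. $\|W_0\|\le C$ and $\theta(W_0)\le d^{-1/3}$, so $\mathcal T>0$ when $K$ is large. By (5) and (12),
$$\|\delta_k\|^2\le\mathcal R(W_k)\le C_0\Big(1+\max_{l\le k}s_2(W_l)\Big)$$
for large $d$, with $C_0$ independent of $K$.

Direct substitution gives
$$\mathcal Ls_2=4\Big[\tau(AS^2)-\frac{s_As_2}\kappa\Big]-4a\Big[s_3-\frac{s_2^2}\kappa\Big]+2\gamma\mathcal R\big[(2a+c)\kappa^2+c\kappa-cs_2\big].$$
Cauchy–Schwarz gives $s_2^2\le\kappa s_3$, and $|s_A|\le\kappa\|A\|$. Therefore $\mathcal Ls_2\le C_1(s_2+\mathcal R)$, with $C_1$ independent of $K$. Proposition 5 and Gronwall's inequality now bound $s_2$ and $\|\delta\|$, for $k<\mathcal T$ with $k\le n$, by a constant independent of $K$.

Choose $K$ so that $s_2/\kappa$ and $\|\delta\|$ stay below $K/2$. Since $(Q^2)_{ii}=w_i^\top Sw_i$, Proposition 4 gives $\mathcal N(W_k)\le2/3$ at these times, w.o.p. One step has Frobenius size $\tilde O(d^{-1/2})$, so w.o.p. it changes $\mathcal N$ by $o(1)$. Hence **$\mathcal T>n$ w.o.p.** Since $\varepsilon$ is arbitrarily small, Proposition 4 proves part 3 of the theorem.

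Now $\mathcal R$ and $\lambda$ are bounded. Hölder's inequality gives $\mathcal Ls_4\le C(1+s_4)$, because the only term of degree five is $-8as_5\le0$. Thus $s_4$ is bounded on $[0,T]$, w.o.p.

It follows that $\mathcal Ls_2$ and $\mathcal Ls_A$ are bounded. By Proposition 5 and (5), $\mathcal R_\perp$ changes by $o(1)$ over any $d^{3/2}$ consecutive steps. Equation (12) then gives, w.o.p.,
$$\mathcal R(W_k)=\frac{\rho+\rho_\sigma+(as_2-2s_A)/(2\kappa)}{1-\beta/2}+o(1),\qquad d^{3/2}\le k\le n.\tag{13}$$

## 7. The Hamilton–Jacobi equation

### Closure

For $Y=y(A)$, define the symmetric matrices
$$\Gamma=S(I+YS)^{-1},\qquad N=(I+YS)^{-1}Y.$$
They satisfy $0\preceq\Gamma\preceq S$, $N\succeq0$, and
$$NS=Y\Gamma,\qquad SNS=S-\Gamma,\qquad N=Y-Y\Gamma Y.$$
Moreover $\Psi_d'[\varphi]=\tau(\varphi(A)\Gamma)$. Computing $g_0,g_1,g_2,g_A$ from $\Psi_d$, we find
$$\tau(N)=\nu(y)-g_2,\qquad \tau(NS)=g_1,\qquad \tau(NS^2)=\kappa-g_0,\qquad \tau(NSA)=g_A.$$

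For $\mathcal F=\frac1d\log\det(I+YS)$, we have $\mathcal F'[Z]=\tau(NZ)$ and $\mathcal F''[Z,Z]=-\tau(NZNZ)$. Hence
$$\mathcal L\mathcal F=\tau(N\mathcal B)-\gamma\mathcal R\big[\tau(N)\tau(N\Sigma)+a\,\tau(NS)^2\big].$$
By the four trace identities, this is exactly the right side of (1), with $\mathcal R$ in place of $R$. The admissibility inequalities also hold. In particular, $g_1\le\kappa$ because $Y\Gamma$ has rank at most $m$ and eigenvalues in $[0,1)$.

### Existence

Differentiating $\Gamma$ in direction $\varphi$ gives $-\Gamma\varphi(A)\Gamma$. Hölder's inequality for traces then yields
$$\|\Psi_d^{(j)}(t,y)\|\le(j-1)!\,s_j\le C_T,\qquad 1\le j\le4.$$

By Borel–Cantelli, almost surely the estimates of Sections 5 and 6 hold eventually, for each integer $T$ and each $y$ in a countable dense subset of $\mathcal C$. Fix such an outcome.

The functions $\Psi_d$ are uniformly Lipschitz in $y$. By Proposition 5, they are also Lipschitz in $t$ up to $o(1)$. Every subsequence therefore has a further subsequence converging for every $y$, locally uniformly in $t$. Forward differences and the bound on the fourth derivative show that directional derivatives up to order three converge too. Their bounds and Taylor estimates pass to the limit.

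By (13) and the closure computation, the limit satisfies (1) and (2).

For the initial condition, note that $\|W_0-G/\sqrt d\|\to0$ almost surely. The Marchenko–Pastur theorem in log-determinant form [15] states that $\frac1d\log\det(I+Gy(A)G^\top/d)$ converges almost surely to (3). The minimizer in (3) is the solution of
$$\omega+\nu\Big(\frac{\omega y}{1+\omega y}\Big)=\kappa.$$
Every subsequential limit is thus a global admissible solution.

### Uniqueness

An admissible solution is Lipschitz in $t$, uniformly on bounded sets. Forward differences show that its first three derivatives in $y$ are jointly continuous. So (1) holds classically.

Let $\Psi^1,\Psi^2$ be two admissible solutions, and let $\Theta=\Psi^1-\Psi^2$. The right side of (1) is quadratic in the $g$'s and affine in $(R,\lambda)$. With $\bar g_j=(g_j^1+g_j^2)/2$, subtraction gives
$$\partial_t\Theta=\Theta'[V]+(R^1-R^2)E_1+(\lambda^1-\lambda^2)E_2.$$
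Here $E_1,E_2$ are the coefficients of $R,\lambda$ in (1), evaluated at $\Psi^2$. The vector field is $V=V_0+(2\alpha+V_1)y+V_2y^2$, with scalar coefficients
$$\begin{aligned}
V_0&=2a+\gamma R^1a\,(\nu(y)-\bar g_2),\\
V_1&=-2\lambda^1-\gamma R^1\big[c(\nu(y)-\bar g_2)+2a\bar g_1\big],\\
V_2&=-\gamma R^1\big[a\bar g_0+c(\kappa-\bar g_1)\big].
\end{aligned}$$
The maps $V,E_1,E_2$ are $C^2$ in $y$, with uniform bounds on bounded sets. Admissibility gives
$$0\le V_0\le C(1+\|y\|),\qquad V_1\le C,\qquad V_2\le0.$$

Fix $t\le T$ and a strictly positive $y\le1$. Solve $\dot y_s=-V(s,y_s)$ backwards from $y_t=y$. Since $V\le C(1+\|y_s\|)$ pointwise, the solution stays bounded. On bounded sets $V\ge-Cy_s$, so it also stays strictly positive. It therefore exists on all of $[0,t]$. The variational equations bound its first two derivatives with respect to $y$, uniformly in $y$.

Since $\Theta(0,\cdot)=0$, integration along this curve gives
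$$\Theta(t,y)=\int_0^t\big[(R^1-R^2)(s)\,E_1(s,y_s)+(\lambda^1-\lambda^2)(s)\,E_2(s,y_s)\big]\,ds.$$
Differentiate once and twice in $y$, and let $y\to0$. We get
$$\big(|s_A^1-s_A^2|+|s_2^1-s_2^2|\big)(t)\le C\int_0^t\big(|R^1-R^2|+|\lambda^1-\lambda^2|\big)\,ds,$$
where superscripts label the two solutions. By (2), $(R,\lambda)$ is an affine function of $(s_A,s_2)$. Gronwall's inequality gives $R^1=R^2$ and $\lambda^1=\lambda^2$, and hence $\Theta=0$.

Uniqueness implies convergence of the whole sequence, which is part 2 of the theorem. Convergence of the derivatives at $y=0$, together with (13), gives part 1. ∎

## 8. Consequences

**Universality and a risk floor.** The limit depends on the student activation only through $(\mu_1^2,a,c,\rho_\sigma)$, and on the teacher only through $(\nu,\rho)$. The teacher's components of degree at least three therefore have exactly the effect of label noise with the same variance. This is a rigorous dynamical counterpart of the prediction in [8].

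Call the teacher *matched* if $\sigma_*=\sigma$, $m_*=m$, $v_j=1$, and its rows are independent and uniform. Assumption 2 then holds almost surely. With $S_*=W_*^\top W_*$, equation (2) becomes
$$R(t)=\frac{\rho_0+2\rho_\sigma+\frac{a}{2\kappa}\lim_d\tau\big((S-S_*)^2\big)}{1-\gamma\mu_1^2/2}\ \ge\ \frac{\rho_0+2\rho_\sigma}{1-\gamma\mu_1^2/2}.$$
For odd activations such as erf and tanh, $a=0$, and equality holds for every $t>0$. This is the exact height of the unspecialized plateau.

**The Gaussian closure is not exact.** Take a matched teacher, $a>0$ and $\gamma=0$. Let $Q^{00},Q^{01},Q^{11}$ be the limits of $\tau(S_*^2)/\kappa$, $\tau(S_*S)/\kappa$ and $\tau(S^2)/\kappa$. The formula for $\mathcal Ls_A$ gives
$$\dot Q^{01}=2a\big[\kappa(Q^{00}-Q^{11})+Q^{01}(Q^{11}-Q^{01})+\mathcal G/\kappa\big],$$
$$\mathcal G=\lim_d\big[\tau(S_*^2S)-\tau(S_*S^2)+\kappa\tau(S^2)-\kappa\tau(S_*^2)\big].$$
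In our time units, the Gaussian-closure equation for $Q^{01}$ in [10] is this equation with $\mathcal G=0$.

**Corollary.** $\mathcal G(t)=8a^2\kappa^3t^2+O(t^3)$ as $t\to0$.

*Proof.* For $\gamma=0$, the characteristics of (1) give
$$\Psi(t,y)=\Psi_0(\ell_t+e_ty)-2a\kappa t,\qquad e_t=\exp\Big(2\alpha t-2\int_0^t\lambda\Big),\qquad \ell_t=2a\int_0^te_s\,ds.$$
Let $\omega$ be the minimizer in (3) at $\ell_t$. Put
$$F_j=\frac{\omega e_t}{(1+\omega\ell_t)^j},\qquad Z=\kappa-\nu\Big(\frac{\omega^2\ell_t^2}{(1+\omega\ell_t)^2}\Big).$$
Differentiating (3) gives
$$\Psi'(t,0)[\varphi]=\nu(\varphi F_1),\qquad -\Psi''(t,0)[\varphi,1]=\nu(\varphi F_1^2)+\nu(\varphi F_2)\,\nu(F_2)/Z.$$

Set $s=2at$ and $x=\alpha/a-\kappa$. Under the Marchenko–Pastur law, the first four moments of $x$ are $0$, $\kappa$, $\kappa$ and $\kappa+2\kappa^2$. Up to a factor independent of $x$,
$$F_j\propto\exp\big((s-j\kappa s^2/2)\,x+O(s^3)\big).$$
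Also $\nu(F_1)=\kappa$, $\nu(F_2)=\kappa(1-\kappa s)+O(s^2)$ and $Z=\kappa+O(s^2)$. Up to $O(s^3)$, we obtain
$$\begin{aligned}
\nu\big((x+\kappa)^2(F_1-\kappa)\big)&=\kappa^2\big[(1+2\kappa)s+(\tfrac12+\kappa-\kappa^2)s^2\big],\\
\nu(xF_1^2)&=\kappa^2\big[2\kappa s+(2\kappa-\kappa^2)s^2\big],\\
\nu(xF_2)\,\nu(F_2)/Z&=\kappa^2\big[s+(\tfrac12-3\kappa)s^2\big].
\end{aligned}$$
The quantity $\mathcal G$ is the first line minus the other two, which equals $2\kappa^3s^2+O(s^3)$. ∎
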